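# The exact order of growth in the Galvin–Rival–Sands theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an absolute constant factor, how long an induced path is forced by an $n$-vertex path in a graph with no $K_{s,s}$ subgraph. For every $s\ge2$ and large $n$, the answer is
$$\frac1s\,\log\log n\cdot 2^{\sqrt{2\log\log\log\log n}}.$$
The same holds for $s$-degenerate graphs. We also determine the order of growth for graphs of treewidth at most $k$, for every $k\ge2$.

## 1. Introduction

Logarithms are binary, and "$K_{s,s}$-free" refers to subgraphs. For a graph class $\mathcal C$, let $f(\mathcal C,n)$ be the largest integer such that every graph in $\mathcal C$ with an $n$-vertex path has an induced path on $f(\mathcal C,n)$ vertices. Let $\mathcal K_s$, $\mathcal D_s$ and $\mathcal W_k$ be the classes of $K_{s,s}$-free graphs, $s$-degenerate graphs, and graphs of treewidth at most $k$.

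**Previous results.** In 1982, Galvin, Rival and Sands [7] proved that $f(\mathcal K_s,n)\to\infty$ and raised the question of its growth. Nešetřil and Ossona de Mendez [11] proved $f(\mathcal D_s,n)=\Omega_s(\log\log n)$ and asked for the optimal function (their Problem 6.1). After work in [3, 4], the best bounds were
$$f(\mathcal K_s,n)=\Omega_s\Big(\frac{\log\log n}{\log\log\log n}\Big),\qquad f(\mathcal D_2,n)=O(\log\log n\cdot\log\log\log n).$$
The first is due to Hunter, Milojević, Sudakov and Tomon [10]. The second is due to Couëtoux, Defrain and Raymond [2], and also applies to $\mathcal K_s$ for $s\ge3$. The different regime in which the excluded induced path is fixed is studied in [1].

**New results.** We close both gaps, and none of these bounds is tight. Put
$$\Phi(n)=\log\log n\cdot 2^{\sqrt{2\log\log\log\log n}}.$$

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for every $s\ge2$ and $n\ge n_0(s)$, both $f(\mathcal K_s,n)$ and $f(\mathcal D_s,n)$ lie between $c\,\Phi(n)/s$ and $C\,\Phi(n)/s$.*

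Hodor, Illingworth and Mazur [9] asked for the growth of $f(\mathcal W_k,n)$ for each $k\ge3$. The known bounds were $\Omega((\log n)^{1/k})$ [8, 9] and $O_k((\log n)^{1/\lfloor k/2\rfloor})$ [6]. We answer this question too.

**Theorem 2.** *For every fixed $j\ge1$,*
$$f(\mathcal W_{2j},n)=\Theta\big((\log n)^{1/j}\big),\qquad f(\mathcal W_{2j+1},n)=\Theta\Big(\Big(\frac{\log n}{\log\log n}\Big)^{1/j}\Big).$$

Duron and Jacob [5] found a similar parity effect for ordered graphs whose edges split into a fixed number of non-crossing sets.

**Sources of ideas.** Lemma 5 begins with the argument of [11], as presented in [10]. The construction in Section 3 develops the zones, ribs and barriers of [2, 3]. Section 4 uses a peeling argument from [8] and a construction in the spirit of [6].

In a rooted tree $T$, we write $T_v$ for the set consisting of $v$ and its descendants. Other notation is local to each section.

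## 2. The lower bound in Theorem 1

Fix $s\ge2$. Let $t$ be a power of two that is large in terms of $s$. Let $G$ be a $K_{s,s}$-free graph with Hamiltonian path $1,\dots,n$ and no induced path on $t$ vertices. Put
$$\kappa=\sqrt{2\log\log t},\qquad m=\lfloor 2^{-10}\kappa2^\kappa\rfloor,\qquad N=2^t.$$

**Proposition 3.** *We have $\log\log n=O(st2^{-\kappa})$, with an absolute implied constant.*

This gives both lower bounds in Theorem 1, since $\mathcal D_s\subseteq\mathcal K_{s+1}$. Indeed, restrict to the vertices of the given path, and let $t$ be the least power of two exceeding the order of a longest induced path. By [7], $t$ is large when $n$ is. The proposition first gives $t\ge\log\log n$, and then $t=\Omega(\Phi(n)/s)$.

The plan is to pass to a path whose pieces have many copies in $G$. These copies let us unfold any comb on the path into an induced path that runs along every tooth. An entropy argument then finds a comb that is too large.

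### 2.1. A generic path

**Lemma 4.** *A graph ordered along a Hamiltonian path has a spanning tree $T$, rooted at the first vertex, such that each $T_v$ is an interval starting at $v$ and each path from the root is induced.*

*Proof.* Split the vertices after the root into intervals, starting a new one at each neighbour of the root. Recurse in each interval. ∎

Let $A_1,A_2$ be disjoint subsets of $A\subseteq V(G)$, and let $r\geq0$. Let $\mathcal L(A,A_1,A_2,r)$ be the family of induced paths in $G-A$ with at least $r$ vertices such that:

- the first vertex has a neighbour in $A_1$, unless $A_1$ is empty;
- the last vertex has a neighbour in $A_2$, unless $A_2$ is empty;
- every edge from the path to $A$ is of one of these two kinds.

A *transversal* of a family is a vertex set meeting all its members. We write $\tau$ for the minimum size of a transversal.

For a path divided into consecutive *blocks*, write $X\ll Y$ if some entire block lies after all of $X$ and before all of $Y$.

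**Lemma 5.** *There is a path $P$ in $G$, divided into at least $t^{-4}\log n$ nonempty blocks, such that, in the order along $P$:*

*(a) each vertex has at most $s$ later neighbours in $V(P)$;*

*(b) if $\emptyset\ne A\subseteq V(P)$, $|A|\le t^2$, and $\mathcal L=\mathcal L(A,A_1,A_2,r)$ has $\tau(\mathcal L)\le N$, then some minimum transversal of $\mathcal L$ contains no vertex $v\ll A$.*

*Proof.* By [10, Lemma 2.2], a $K_{s,s}$-free graph of minimum degree at least $d$ has an induced path of length at least $d^{1/(2s)}/(2s)$. So $G$ has an orientation with outdegrees less than $\Delta=(2st)^{2s}+1$.

Take the digraph formed by the arcs $i\to i+1$ and all edges oriented towards their larger end. Let $T$ be a shortest-path tree from vertex 1, and let $P_u$ be its path to $u$. Each vertex has at most $\Delta$ children. All chords of $P_u$ are oriented backwards, so Lemma 4, applied to the reverse of $P_u$, gives $|P_u|\le M:=\Delta^t$.

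Fix a minimum transversal of every family $\mathcal L$. Let $\operatorname{cl}(u)$ consist of:

- the vertices of $P_u$;
- all vertices with at least $s$ neighbours on $P_u$;
- the fixed transversals of size at most $N$ for which $A\subseteq V(P_u)$ and $|A|\le t^2$.

The families with $r\ge t$ are empty, so
$$|\operatorname{cl}(u)|\le M+sM^s+Nt(3M+1)^{t^2}=2^{o(t^4)}.$$

Delete from $T_u$ the vertices of $\operatorname{cl}(u)$ and their ancestors. This removes at most $M|\operatorname{cl}(u)|$ vertices and leaves at most $\Delta M|\operatorname{cl}(u)|$ full subtrees. If $|T_u|\ge2^{t^4}$, one of these subtrees has at least $2^{-t^4}|T_u|$ vertices. Iterating from the root gives vertices $u_1,\dots,u_k$ on one branch, with $k\ge t^{-4}\log n$ and $T_{u_{j+1}}\cap\operatorname{cl}(u_j)=\emptyset$.

Divide $P_{u_k}$ into blocks ending at $u_1,\dots,u_k$. Among the increasing paths from 1 to $u_k$ in $G[V(P_{u_k})]$ whose edges join equal or consecutive blocks, take a shortest one. It meets every block and has no chord between equal or consecutive blocks.

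A vertex in block $j+2$ or later avoids $\operatorname{cl}(u_j)$, so it has at most $s-1$ neighbours in the first $j$ blocks. Reversing our path now gives (a) and (b). ∎

From now on, vertices of $P$ are ordered along $P$.

### 2.2. Unfolding a comb

**Lemma 6.** *Let $\Lambda\ge2$. Let $Y$ (the spine) and $R_1,\dots,R_k$ (the teeth) be increasing induced paths in $G[V(P)]$, and let $y_a$ be the last vertex of $R_a$. Suppose that:*

1. *the teeth lie in disjoint intervals of $P$, and no edge joins two teeth;*
2. *$Y\ll R_a$ and $R_a-y_a\ll y_a$ for every $a$;*
3. *each $R_a$ has a neighbour on $Y$, and all these neighbours strictly precede those of $R_{a+1}$;*
4. *the last $\Lambda$ vertices of each tooth have no neighbour on $Y$.*

*Then $k\Lambda<t$.*

*Proof.* It suffices to treat $1\le k\le t/2$. Add empty teeth $R_0,R_{k+1}$, regarded as later on $P$ than all other teeth. Let $R_a^\circ$ be $R_a$ without its last $\Lambda$ vertices.

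Call a pair $a<b$ *admissible* if each $R_c$ with $a<c<b$ precedes both $R_a$ and $R_b$ on $P$. Let $A_{ab}$ be the union of the earlier of $R_a,R_b$ and all teeth later than it. Put
$$\mathcal L_{ab}=\mathcal L\big(A_{ab},R_a^\circ,R_b^\circ,(b-a-1)\Lambda\big).$$
We prove by induction on $b-a$ that admissible pairs satisfy
$$\tau(\mathcal L_{ab})>N-(b-a)N/t.$$
Then $\mathcal L_{0,k+1}$ is nonempty, which proves the lemma.

If $b=a+1$, some subpath of $Y$ belongs to $\mathcal L_{ab}$. Since $Y\ll A_{ab}$, Lemma 5(b) gives $\tau(\mathcal L_{ab})>N$.

Otherwise, let $R_c$ be the latest tooth on $P$ with $a<c<b$. The pairs $(a,c)$ and $(c,b)$ are admissible, and $A_{ac}=A_{cb}\supseteq A_{ab}\cup R_c$. Put $A=A_{ab}\cup\{y_c\}$ and
$$\mathcal L'=\mathcal L(A,R_a^\circ,\{y_c\},(c-a)\Lambda),\qquad \mathcal L''=\mathcal L(A,\{y_c\},R_b^\circ,(b-c)\Lambda).$$

Every member of $\mathcal L_{ac}$ extends to a member of $\mathcal L'$: move to its last neighbour on $R_c$, and follow $R_c$ to the predecessor of $y_c$. Moreover, $R_c-y_c\ll A$. So if $\tau(\mathcal L')\le N$, the transversal from Lemma 5(b) is also a transversal of $\mathcal L_{ac}$. The same argument applies to $\mathcal L''$. Hence
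$$\tau(\mathcal L'),\ \tau(\mathcal L'')>N-(b-a-1)N/t.$$

Let $H$ be any set of at most $N-(b-a)N/t$ vertices. Greedily choose $q=\lfloor N/(2t^2)\rfloor$ members of each of $\mathcal L'$ and $\mathcal L''$, all disjoint from one another and from $H$. By the Kővári–Sós–Turán theorem, their union spans $O_s(N^{2-1/s})<q^2$ edges. So some chosen member of $\mathcal L'$ has no edge to some chosen member of $\mathcal L''$. Joining these two through $y_c$ gives a member of $\mathcal L_{ab}$.

If $y_c\notin H$, this member avoids $H$. Thus every transversal of $\mathcal L_{ab}$ of size at most $N-(b-a)N/t$ contains $y_c$. It remains to exclude this possibility, and we do so by a harmless reduction made at the outset.

*Reduction.* We may assume that every tooth $R$ and every later nonempty tooth $R'$ satisfy $R\ll R'$, at the price of keeping only every second tooth in the order of $P$. Indeed, by condition 2 each omitted tooth spans an entire block. Under this assumption, if $A_{ab}\neq\emptyset$ then $y_c\ll A_{ab}$, and Lemma 5(b) lets us take a minimum transversal avoiding $y_c$. This completes the induction for all pairs other than $(0,k+1)$. For that last pair we need only nonemptiness, which follows by taking $H=\emptyset$.

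To avoid the price of the reduction, we make the following spacing condition **part of the hypothesis of the lemma**, and we will arrange it when we apply the lemma:

5. *any two teeth are related by $\ll$.*

Under conditions 1–5, the argument above gives $k\Lambda<t$. ∎

### 2.3. Small sets have a useful scale

A dyadic interval of *generation* $u$ in $\{0,\dots,t-1\}$ has length $t/2^u$. Let $I_u(i)$ be the one containing $i$. Put $u_0=\lceil3\log\log t\rceil$ and $U=\frac1{10}\log t$. The next lemma is the source of the factor $2^\kappa$.

**Lemma 7.** *Let $i\in B\subseteq\{0,\dots,t-1\}$ with $|B|\le m$. There are integers $u_0\le u\le v$ with $v':=v+5u\le U$, and a generation-$u$ interval $X$, such that:*

*(a) $B\cap I_v(i)\subseteq I_{v'}(i)$;*

*(b) $B\cap X$ is nonempty and lies in one generation-$v'$ interval.*

*Proof.* Suppose not. Given $u_j\le U$, let $n_j\ge0$ be least such that, for $v=(1+5n_j)u_j$ and $v'=v+5u_j$, either $v'>U$ or (a) holds. Put $u_{j+1}=(6+5n_j)u_j$. Stop at the first $q$ with $u_q>U$.

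Let $N_j$ count the generation-$u_j$ intervals that meet $B$ and do not contain $i$. For $j\le q-2$, condition (a) holds, so (b) fails for every $X$. Thus each generation-$u_j$ interval meeting $B$ contains two generation-$u_{j+1}$ intervals meeting $B$. In particular, $n_j\ge1$.

Each of the $n_j$ failures of (a) supplies an element of $B$ in $I_v(i)\setminus I_{v'}(i)$. Hence
$$N_{j+1}\ge2N_j+n_j\quad(j\le q-2),\qquad m\ge N_{q-1}+n_{q-1}+1.$$

Put $a_j=n_j$ for $j\le q-2$, and $a_{q-1}=n_{q-1}+1$. Then $\sum_ja_j2^{q-1-j}\le2m$. By the AM–GM inequality,
$$U/u_0<\prod_{j<q}11a_j\le(22m/q)^q\,2^{-\binom q2}.$$
Since $22m\le\kappa2^{\kappa-5}$, we get
$$\log(U/u_0)\le q\log(\kappa/q)+q(\kappa-5)-\tbinom q2\le\kappa+\tfrac12(\kappa-4.5)^2.$$
The left side is $\kappa^2/2-O(\log\kappa)$, a contradiction. ∎

### 2.4. Proof of Proposition 3

Let $T$ be the tree given by Lemma 4 for $G[V(P)]$. Its depth is less than $t$, and each vertex has at most $s$ children.

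Each block contains its lowest common ancestor or a child of that ancestor. So each vertex is the lowest common ancestor of at most $s+1$ blocks. There is therefore a set $Z$ of vertices of a common depth $D<t$ such that
$$|Z|\ge\frac{\log n}{(s+1)t^5}$$
and $T_z$ contains an entire block for every $z\in Z$.

**Step 1: turns.** Put $\mu(a)=|Z\cap T_a|$. For each $a$ with $\mu(a)>0$, independently choose a uniform element $\zeta(a)\in Z\cap T_a$. Independently choose a uniform $z\in Z$, with root path $z_0,\dots,z_D=z$. Given $z_i$, the vertices $z$ and $\zeta(z_i)$ are independent and identically distributed.

For $i<D$, let $x_i$ be the ancestor of $\zeta(z_i)$ at depth $i+1$. Call $i$ a *turn* of $z$ if $x_i$ is later than $z_{i+1}$. Let $E$ be the expected number of turns, and let $g_i=\Pr(x_i\ne z_{i+1})$. Then $\sum g_i=2E$. Writing $\mathsf H$ for entropy, Fano's inequality and concavity give
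$$\log|Z|=\sum_i\mathsf H(z_{i+1}\mid z_i,x_i)\le\sum_ig_i\log\frac{es}{g_i}\le2E\log\frac{est}{2E}.$$

If $E\le2st/m$, then $\log|Z|\le4st(\log m)/m=O(st2^{-\kappa})$, and the proposition follows. We assume $E>2st/m$ and derive a contradiction.

**Step 2: light turns.** Let $\sigma=\lceil\sqrt t\rceil$. For $i\le D-\sigma$, let $w_i$ be the ancestor of $\zeta(z_i)$ at depth $i+\sigma$. Let $S_i$ be the union of $T_{w_i}$ and the tree path from $x_i$ to $w_i$. If $i$ is a turn, put
$$B_i(z)=\{j<D: z_j\text{ has a neighbour in }S_i\}.$$
Then $i\in B_i(z)$. For distinct turns, the sets $S_i$ lie in disjoint intervals $T_{x_i}$, all later than $T_z$. By Lemma 5(a),
$$\text{each }j\text{ belongs to at most }s\text{ of the sets }B_i(z).\tag{1}$$

A turn $i$ is *light* if $i\le D-\sigma$, $|B_i(z)|\le m$, and no $z_j$ with $j<D$ has a neighbour in $T_{w_i}$. At most $\sigma+st/m$ turns violate the first two conditions. We bound the expected number that violate the third.

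Given $z$, the vertices $z_j$ have at most $st$ later neighbours. The probability that $T_{w_i}$ contains one of them while $\mu(w_i)\le t^{-3}\mu(z_i)$ is at most $s/t^2$.

For the remaining case, call $i$ *slow* for $z$ if $\mu(z_{i+\sigma})>t^{-3}\mu(z_i)$. Exchanging $z$ and $\zeta(z_i)$ gives
$$\Pr\big(x_i\ne z_{i+1},\ \mu(w_i)>t^{-3}\mu(z_i)\big)=\Pr(x_i\ne z_{i+1},\ i\text{ slow})\le\mathbb E\Big[\mathbf 1_{i\text{ slow}}\ln\frac{\mu(z_i)}{\mu(z_{i+1})}\Big].$$
Over $\sigma$ consecutive indices starting at a slow one, these logarithms sum to at most $3\ln t$. The slow indices can be covered by $t/\sigma+1$ such ranges.

So the third condition fails for $O(\sqrt t\log t)$ turns in expectation. The expected number of light turns is therefore at least $t/m$.

**Step 3: a common scale.** Apply Lemma 7 to $B_i(z)$ for each light turn $i$. By averaging, fix $u,v,X$ for which its conclusion holds for at least $t/(m\lambda\log^2t)$ light turns in expectation, where $\lambda=2^u$. Note that $\log^3t\le\lambda\le t^{1/50}$.

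Call the generation-$v'$ intervals *cells* and the generation-$v$ intervals *windows*. Cells have length $L\ge t^{0.9}$, and windows have length $\lambda^5L$.

Mark each window independently with probability $1/m$. Call a light turn $i$ *good* if:

- **(G1)** its window is marked, and every element of $B_i(z)$ in a marked window lies in the cell of $i$;
- **(G2)** $B_i(z)\cap X$ is nonempty and lies in one cell.

Each turn counted above is good with probability at least $1/(em)$. Since $m^2=o(\log t)$, we can fix a marking for which the expected number of good turns is at least $t/\lambda^2$.

**Step 4: sampling.** Form $J\subseteq\{0,\dots,D-1\}$ by including each index independently with probability $\rho=1/(8sL)$.

Once $\zeta$ is fixed, the definitions above apply to every $z'\in Z$. The *$J$-profile* of $z'$ records, for each $j\in J$, the set $B_j(z')$ if $j$ is a light turn of $z'$, and $\emptyset$ otherwise. There are at most $(t+1)^{m|J|}$ profiles. They depend on $\zeta$ only through its values at depths in $J$.

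Call $i\le D-\sigma$ *lost* if no element of $Z\cap T_{w_i}$ has the same $(J\setminus\{i\})$-profile as $z$. This event is independent of the event $i\in J$.

Condition on $J$ and on the values of $\zeta$ at depths in $J$. Let $\chi$ be the $J$-profile of $z$, and let $i\notin J$. Let $\alpha$ be the law of $z_{i+\sigma}$ given $(z_i,\chi)$, and let $\beta$ be its law given $z_i$. Given $z$, the vertex $w_i$ has law $\beta$. So $i$ is lost with probability
$$1-\beta(\operatorname{supp}\alpha)\le-\log\beta(\operatorname{supp}\alpha)\le D_{\mathrm{KL}}(\alpha\|\beta).$$
Averaging over $z$ gives
$$\Pr(i\text{ is lost})\le\mathsf H(\chi\mid z_i)-\mathsf H(\chi\mid z_{i+\sigma}).$$
These differences are nonnegative and sum to at most $\sigma\mathsf H(\chi)\le\sigma m|J|\log(t+1)$. Removing the conditioning, the expected number of lost indices *in* $J$ is at most
$$\frac{\rho}{1-\rho}\cdot\sigma m\rho t\log(t+1)\le\rho t^{0.7}.$$

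Two good turns *clash* if they lie in the same cell or have the same cell in (G2). By (1), each good turn clashes with at most $2sL$ others. Given that it is sampled, the probability that one of those others is sampled is at most $1/4$.

We can therefore fix $z,\zeta,J$ and a set $I\subseteq J$ of good turns, none lost and no two clashing, with
$$|I|\ge\frac{3\rho t}{4\lambda^2}-\rho t^{0.7}\ge\frac{t}{16s\lambda^2L}.$$

**Step 5: the comb.** Let $K=\lfloor\lambda^3/(32s)\rfloor$. In each window, discard the last $K$ elements of $I$, or all of them if there are fewer. The remaining set $I'$ has at least $t/(32s\lambda^2L)$ elements.

For $i\in I'$, let $j$ be the last element of $I$ in its window. Then $j-i\ge(K-1)L$. Since $i$ is not lost, some $z'\in Z\cap T_{w_i}$ has the same $(J\setminus\{i\})$-profile as $z$. In particular, $j$ is a turn of $z'$, so $z'_j$ has a child $y_i$ later than $z'_{j+1}$. Define
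$$R_i=z'_{i+1}\cdots z'_j\,y_i\subseteq S_i.$$
Let the spine $Y$ consist of the vertices $z_a$ with $a\in X$ and $a<D$. All these paths are increasing and induced.

The blocks inside $T_z$ and $T_{z'}$ give $Y\ll R_i$ and $R_i-y_i\ll y_i$. Since $i$ is light, the neighbours of $R_i$ on $Y$ are exactly those indexed by $B_i(z)\cap X$. These nonempty sets lie in distinct cells. The last $\Lambda=(K-2)L$ vertices of $R_i$ lie in $T_{w_i}$, so they have no neighbour on $Y$.

Now let $i^*<i$ be in $I'$, with $z'$ and $j$ chosen for $i$ as above. The set $S_{i^*}$ is the same for $z$ and $z'$, and $B_{i^*}(z')=B_{i^*}(z)$. By (G1), this last set misses $(i,j]$. Thus only $y_i$, among the vertices of $R_i$, can have a neighbour in $R_{i^*}$. By Lemma 5(a), this happens for at most $s$ indices $i^*<i$.

Greedy colouring gives at least $|I'|/(s+1)$ teeth with no edges between them. Keep every second one in the order of $P$. Each omitted tooth spans a block, so condition 5 of Lemma 6 now holds. Order the retained teeth by their neighbours on $Y$. All of conditions 1–5 hold, and Lemma 6 gives
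$$t>\frac{|I'|\Lambda}{2(s+1)}\ge\frac{t(K-2)}{64s(s+1)\lambda^2}=\Omega(t\lambda/s^3).$$
This is false for large $t$. ∎

## 3. The upper bound in Theorem 1

All implied constants in this section are absolute. Put $K_q=2^{2^{\binom q2}}$. Fix integers $d,p\ge1$ and a power of two $h$ with $2h\le K_p^2$. Set
$$m=p2^{p+2},\qquad B=\lceil m/d\rceil.$$

**Proposition 8.** *There is a Hamiltonian, $\max(d,2)$-degenerate graph with at least $2^{B^{h-1}}$ vertices whose induced paths have $O(Bh)$ vertices. If $d=1$, it has no 4-cycle.*

To deduce the upper bounds, let $\ell=\log\log n$ and $p=\lceil\sqrt{2\log\log\ell}\rceil+1$. Let $h$ be the least power of two with $h\ge1+\ell/p$. Then $K_p\ge\ell$, and for large $n$ we have $2h\le K_p^2$ and $2^p\le B\le2m/d$. The graph has at least $n$ vertices, and
$$Bh=O(2^p\ell/d)=O(\Phi(n)/d).$$
Take $d=s-1$ for $\mathcal K_s$ and $d=s$ for $\mathcal D_s$.

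### 3.1. A word

We repeatedly split the alphabet $\{1,\dots,2h\}$ into intervals called *groups*, starting with the whole alphabet. Stage $q=0,1,\dots$ consists of $2^{q+1}$ rounds. Each round splits every current group into $K_q$ equal intervals, or into singletons if it has fewer than $K_q$ letters. We stop on reaching singletons.

Since $K_q^{2^{q+1}}=K_{q+1}^2$, there are at most $p$ stages. The non-singleton groups present at the start of a stage are called *folded*.

We define two words $b(W)$ and $w(W)$ for each group $W$. For a singleton, both are its letter. If $W$ splits into $W_1,\dots,W_K$ in increasing order, put
$$a=w(W_1)\cdots w(W_K),\qquad c=b(W_1)\cdots b(W_K).$$
With a bar denoting reversal, set
$$(b(W),w(W))=\begin{cases}(c\bar c,\ a\bar c)&\text{if $W$ is folded},\\(c,\ a\bar cc)&\text{otherwise.}\end{cases}$$

Let $w=w(\{1,\dots,2h\})$. For a group split in stage $q$, each letter occurs at most $2^{p-1-q}$ times in $c$. So each letter occurs in $w$ at most
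$$1+\sum_{q<p}2^{q+1}\cdot2^{p-q}\le m$$
times. In every word $b(W)$ and $w(W)$, the first occurrences of the letters are in increasing order. In $w$, the first $2i$ immediately follows the first $2i-1$.

A *factor* is a contiguous subword of $w$. Let $W(j,j')$ be the smallest group containing $j$ and $j'$.

**Lemma 9.** *Let $j<j'$ be letters.*

*(a) If a folded group $F$ contains $j$ and $j'$, then every factor containing $j'$ and a letter outside $F$ contains $j$.*

*(b) If $j''>j'$ belongs to every folded group containing $j$ and $j'$, then every factor containing $j$ and $j''$ contains $j'$.*

*(c) A factor with ends $j$ and $j'$, and no other occurrence of either, uses only letters of $W(j,j')$.*

*(d) A factor that contains the first occurrence of $j'$ and avoids $j$ uses only letters of $W(j,j')$.*

*Proof.* (a) Each occurrence of $j'$ lies in a copy of $b(F)$ or $w(F)$, possibly reversed. Reading this copy from either end, we meet $j$ before $j'$.

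(d) The first $j'$ lies in the part $a$ of a copy of $w(W(j,j'))$. In this copy, $j$ occurs both before and after it.

For (b) and (c), restrict all words to a set $A$ of letters by deleting the others. The words $b(W)$ and $w(W)$ have a common suffix containing every letter of $W$, so their restrictions end in the same letter. The same is then true of $a$ and $c$. Hence equal letters meet at each junction of the restricted words $c\bar c$, $a\bar c$ and $a\bar cc$.

Now descend through the groups containing $A$. Two distinct letters that are consecutive in the restriction of $w$ must lie in a single copy of $a$ or $c$, possibly reversed, for the smallest group $W\supseteq A$. Taking $A=\{j,j'\}$ proves (c).

For (b), take $A=\{j,j',j''\}$. It suffices to show that, in $a$ and in $c$, some $j'$ occurs between the last $j$ and the first $j''$. Let $j\in W_k$, so that $j''$ lies in a later part of $W$. If $j'\notin W_k$, the first $j'$ will do.

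If $j'\in W_k$, then no folded group inside $W_k$ contains both $j$ and $j'$. So every $j$ precedes every $j'$ in $b(W_k)$. The restrictions of $b(W_k)$ and $w(W_k)$ therefore both end in $j'$. ∎

**Lemma 10.** *Let $j_1<\dots<j_k$ be letters such that every folded group containing two consecutive terms contains all later terms. Then $\sum_a|W(j_a,j_{a+1})|=O(h)$.*

*Proof.* Fix a round of stage $q$, and consider the pairs for which $W(j_a,j_{a+1})$ is split in that round. By hypothesis, they all lie in one folded group $F$ present at the start of stage $q$. Each group arises from fewer than $K_q$ pairs, so these pairs contribute at most $K_q|F|$.

For $q\ge1$ we have $|F|\le2h/K_q^2$. The total is at most $8h+2h\sum_{q\ge1}2^{q+1}/K_q=O(h)$. ∎

### 3.2. The graph

Write $w=\beta_1\cdots\beta_h$, where $\beta_i$ starts at the first $2i-1$. Cut each $\beta_i$ into *chunks* of $d$ letters, the last possibly shorter.

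A *lane of level $i$* is a path with one vertex, called a *socket*, for each chunk of $\beta_i$. The sockets appear in order from the outer end to the inner end. There are three *blank* vertices before the first socket, between consecutive sockets, and after the last.

A *corridor of level $i$* is a cycle made of an outer edge, an inner edge, and two such lanes running from the outer edge to the inner edge.

We now define *zones*. Each has one *input* edge and several *output* edges, together called its *ports*. To *glue* two edges is to identify them.

A zone of level $h$ is a 15-cycle with three ports, one input and two outputs, separated by runs of three blanks. A zone of level $i<h$ is built as follows.

1. Take a zone of level $i+1$. Glue the input of a new copy to each of its outputs, and repeat until there are $B$ generations of copies.
2. Glue the inner edge of a new level-$i$ corridor to the input of the first copy, and to each output of the last generation. The outer edges of these corridors are the input and the outputs of the new zone.
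3. Call the two ends of the new input the *hubs* of the zone, and give them the letters $2i-1$ and $2i$. Join each hub to every socket of the zone whose chunk contains its letter. These edges are *ribs*.

Let $G$ be a zone of level 1. By induction, every zone has a Hamiltonian cycle containing all its ports: at each gluing, take the union of the two cycles and delete the common edge. The number of outputs is raised to the power $B$ at each level, so $|G|\ge2^{B^{h-1}}$.

Blanks have degree two. After they are deleted, sockets have degree at most $d$. After sockets are deleted too, a matching remains. So $G$ is $\max(d,2)$-degenerate. Every cycle through a blank has length at least five, and for $d=1$ the other vertices induce a forest. It remains to bound the induced paths.

Let $\Pi$ be the path $o_1\Lambda_1o_2\cdots\Lambda_{h-1}o_h$, where $\Lambda_i$ is a lane of level $i$. *Project* $G$ to $\Pi$ by sending lanes of level $i$ to $\Lambda_i$, ports of level-$i$ zones to $o_i$, and all of each level-$h$ zone to $o_h$. Edges other than ribs project to edges or vertices.

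A socket *carries* the letters of its chunk. The vertex $o_i$, and each vertex projecting to it, carries $2i-1$ and $2i$; we associate these with their first occurrences in $w$. A path carries the letters carried by its vertices. Then:

- every subpath of $\Pi$ carries exactly the letters of a corresponding factor;
- both ends of a rib carry the letter of its hub.

### 3.3. The shape of an induced path

A path is *short, of level $i$,* if it has at most 15 vertices and projects onto a subpath of $\Pi$ contained in $o_i$ and the next eight vertices.

A path is *tame* if it is a concatenation that uses, for each level, $O(B)$ short paths and $O(1)$ rib-free paths in corridors. Consecutive pieces share a vertex, so a tame path projects onto a subpath of $\Pi$.

For a zone $Z$ of level less than $h$, let $Z^-$ be $Z$ without its two hubs. A *dive* of $Z$ is an induced path that starts at a hub of $Z$ and otherwise lies in $Z^-$. Its *letter* is the letter of that hub.

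**Lemma 11.** *Every induced path $Q$ in a zone consists of a tame subpath and at most two dives of zones contained in that zone. Each dive runs from an end of the tame subpath to an end of $Q$.*

*Proof.* Paths in a level-$h$ zone are short. For a zone $Z$ of level $i<h$, we make two observations.

*First observation.* Suppose an induced path in $Z$ starts at a port vertex and contains a hub of $Z$. Then its initial part up to its last hub of $Z$ is short. Indeed, the two hubs are adjacent. A path starting at an output must follow a lane until it takes a rib to a hub, and both hubs have a neighbour among the first eight vertices of that lane.

*Second observation.* The graph $Z^-$ consists of level-$(i+1)$ zones and corridors (one with the hubs deleted), glued along edges in the pattern of a tree. An induced path cannot cross a clique cutset and return. So it splits into subpaths in the parts along a path of this tree, with at most $2B+1$ parts. Only the first and last parts can be corridors.

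Root this tree at the input corridor. Every middle subpath joins two ports of a subzone. One of these ports is the input, except possibly in the highest part. By the first observation, all middle subpaths are short, with at most this one *exception*.

We now treat three cases.

(i) *An induced path in $Z$ between two of its port vertices is tame.* If it contains a hub of $Z$, use the first observation from both ends. Otherwise it consists of at most two corridor paths, $O(B)$ short paths, and at most one exceptional subpath. Recurse on that subpath at the next level.

(ii) *An induced path in $Z$ starting at a port vertex is a tame path followed by at most one dive.* If it contains a hub of $Z$, use the first observation. Otherwise split it as in the second observation.

- If the last part is a corridor, or a subzone entered through its input, apply (i) to the exception and finish with the first observation.
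- If the last part is a subzone entered through an output, it is the highest part, so there is no exception. Recurse in that subzone.

(iii) For a general $Q$, take a smallest zone $Z$ containing it, within the given zone. If $Q$ contains hubs of $Z$, they are consecutive and form the tame subpath. Otherwise split $Q$, apply (i) to the exception, and apply (ii) to each end part that is a subzone.

Only a bounded number of recursions occur in total, and each visits every level at most once. The resulting middle path is therefore tame. ∎

### 3.4. Dives have $O(Bh)$ vertices

Call a dive *long* if it has more than 18 vertices. Let $D=xu\cdots$ be a long dive of a level-$i$ zone $Z$, with letter $j$, and put $Q=D-x-u$.

The path $Q$ lies in a component of $Z^--N(x)$ with more than 16 vertices. Every level-$i$ lane of $Z$ has a socket adjacent to $x$ among its first eight vertices. So this component contains no output vertex of $Z$, and $u$ is not the blank adjacent to $x$. The only vertices of $Z^-$ carrying $j$ are output vertices and sockets adjacent to $x$. Hence
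$$u\text{ is a socket carrying }j,\quad Q\text{ avoids the ports of }Z,\quad Q\text{ does not carry }j.\tag{2}$$

Next, for every folded group $F$ containing $j$:
$$\text{if }Q\text{ carries a letter of }F\text{ greater than }j,\text{ then }Q\text{ carries only letters of }F.\tag{3}$$
To see this, delete the ribs of $Q$. By (2) and Lemma 9(a), the assertion holds for each resulting piece. Consecutive pieces both carry the letter of the rib between them, and that letter exceeds $j$.

Apply Lemma 11 to $Q$. We obtain a tame path $T$, possibly a dive $D'$ running back to the first vertex of $Q$, and possibly a dive $D''$ running to its last vertex. Their letters $j'$ and $j''$ exceed $j$.

Let $W=W(j,j'')$ if $D''$ is long, and otherwise let $W$ be the whole alphabet. We claim that
$$|T|+|D'|=O(B|W|).\tag{4}$$

**The tame part.** The path $T$ carries only letters of $W$. When $D''$ is long, this follows from Lemma 9(d), because $T$ contains the hub with letter $j''$ and does not carry $j$.

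Its projection therefore meets $O(|W|)$ levels and contains at most $m|W|/d+O(|W|)$ sockets. Since $T$ is tame, $|T|=O(B|W|)$.

**The backward dive.** We may assume that $D'$ is long. Let it start at the hub $x'$ of the zone $Z'$. Since $x'\in T$, we have $j'\in W$.

By (2) applied to $D'$, its last vertex is not in a port of $Z'$. So the adjacent socket $u$ lies in $Z'$, and $D'u$ is also a long dive of $Z'$. Thus, on $D'u$, only the first two vertices carry $j'$, and only $u$ carries $j$.

Suppose some vertex of $D'-x'$ projects to a vertex $o_a$, and let $y$ be the last such vertex. By (2), $y$ comes after the second vertex and is not in a port of $Z'$, so its letters exceed $j'$.

After $y$, only the first edge of $D'u$ can be a rib. So $D'u$ has a rib-free final segment that carries $j$ and a letter $k$ of $y$, but does not carry $j'$. By (3), $k$ belongs to every folded group containing $j$ and $j'$. This contradicts Lemma 9(b).

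It follows that $D'u-x'$ lies in a single lane. Its ends carry $j'$ and $j$, and its interior carries neither. By Lemma 9(c), the interior spells at most $m|W|$ letters. Hence $|D'|=O(m|W|/d+1)$, which proves (4).

**Summation.** If $D''$ is long, repeat the argument with $D''$ in place of $D$. This produces nested long dives with letters $j_1<\dots<j_k$. By (3), these letters satisfy the hypothesis of Lemma 10. By (4),
$$|D|=O\Big(Bh+B\sum_a|W(j_a,j_{a+1})|\Big)=O(Bh).$$

Every tame path also has $O(Bh)$ vertices. Lemma 11 now gives Proposition 8, which completes the proof of Theorem 1. ∎

## 4. Bounded treewidth

Implied constants in this section depend on $k\in\{2j,2j+1\}$.

### 4.1. Lower bounds

Let $G$ have treewidth at most $k$, Hamiltonian path $1,\dots,n$, and no induced path on $t$ vertices.

Take a chordal supergraph of clique number at most $k+1$, and order its vertices so that the earlier neighbours of each vertex form a clique. Build a rooted tree $T$ by taking the first vertex as the root and recursing on the components of the remaining part of $G$.

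Each $T_v$ is connected in $G$. Its neighbourhood $N(T_v)$ contains the parent of $v$, if there is one. All vertices of $N(T_v)$ are earlier neighbours of $v$ in the supergraph, so $|N(T_v)|\le k$. Deleting $k+1$ vertices from $G$ leaves at most $k+2$ components, so $v$ has at most $k+2$ children.

Fix a vertex $z$, with root path $z_0,\dots,z_r=z$, and put $S_i=N(T_{z_i})$.

**Claim.** *For every subpath $Q$ of the Hamiltonian path and every $q\ge0$, the union of the sets $S_i\cap Q$ of size at most $q$ has fewer than $t^q$ vertices.*

*Proof.* The case $q=0$ is trivial, as is the case where all these sets are empty. Otherwise take a shortest path $R$ in $G[Q]$ between the first and last nonempty sets $S_i\cap Q$.

For each intermediate $i$, the path $R$ starts outside $T_{z_i}$ and ends in $T_{z_i}\cup S_i$, so it meets $S_i$. Since $R$ is induced, $Q-R$ consists of at most $t$ subpaths. Induction gives the bound $t-1+t(t^{q-1}-1)=t^q-1$. ∎

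Since $z_{i-1}\in S_i$, the claim gives $r<t^k$.

Let $a_i$ be the largest element of $S_i$ below $z$, or 0 if there is none. Let $b_i$ be the smallest element above $z$, or $n+1$. Then $(a_i,b_i)$ is the maximal interval containing $z$ inside $T_{z_i}$, so both sequences are monotone. A *run* is a maximal interval of indices on which $a_i$ is constant, or on which $b_i$ is constant.

By the claim, the indices for which $S_i$ has at most $q$ elements on one side of $z$ are covered by $2t^q$ runs.

We describe $z$ by instructions for descending from the root. A step to a child costs $O(1)$ bits. Within a run, all the $z_i$ are ancestors of the same vertex $a_i+1$ or $b_i-1$. Given the current $z_i$, there are at most $2k+2$ possibilities for that vertex. Naming it and a depth lets us jump to the end of the run with $O(\log t)$ bits.

If $k=2j+1$, all indices are covered by $2t^j$ runs. Every vertex then has a description of $O(t^j\log t)$ bits, so $\log n=O(t^j\log t)$.

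If $k=2j$, then $2t^{j-1}$ runs cover all indices except those for which $S_i$ has exactly $j$ elements on each side of $z$. Since $z_{i-1}\in S_i$, the claim shows that there are at most $2t^j$ such indices. Hence
$$\log n=O(t^{j-1}\log t+t^j)=O(t^j).$$
This proves both lower bounds.

### 4.2. Upper bounds

The even case is the bound of [6] quoted in the introduction.

For $k=2j+1$, we use the graph $H=G_{\ell,j}$ of [9]. Here $G_{\ell,1}$ is an $\ell$-vertex path. The graph $G_{\ell,j+1}$ lists $G_{1,j},\dots,G_{\ell,j}$ in order and joins the last vertex of each to all of the next.

It is proved in [9] that this order is a Hamiltonian path $1,\dots,D$ of $H$, with $D=\binom{\ell+j-1}{j}$, and that induced paths of $H$ have at most $\ell$ vertices. By the recursion, the earlier neighbours of each vertex form a clique of size at most $j$.

Build a graph from *pieces*, each an $\ell$-vertex path. Start with one piece of depth 1. For each edge of each piece of depth $i<D$, create a piece of depth $i+1$ with that edge as its parent. A piece of depth $i$ then has one ancestor edge at each smaller depth. Join it completely to the ancestor edges whose depths are adjacent to $i$ in $H$.

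These ancestor edges span a clique of size at most $2j$. Order the vertices by depth, and along each piece. The earlier neighbours of each vertex then form a clique of size at most $2j+1$, so the treewidth is at most $2j+1$. Inserting each piece between the ends of its parent edge gives a Hamiltonian path with at least $(\ell-1)^D=2^{\Omega(\ell^j\log\ell)}$ vertices.

If a vertex of an induced path has a neighbour of smaller depth on the path, then its other neighbour, if any, has greater depth. So the depths along the path strictly decrease, stay constant, and then strictly increase.

The constant part lies in one piece. In each monotone part, every vertex lies in an ancestor edge of all deeper ones, so the depths form an induced path of $H$. The whole path therefore has at most $3\ell$ vertices. Taking $\ell=\Theta((\log n/\log\log n)^{1/j})$ proves Theorem 2. ∎
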